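\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\RP}{{\mathbb R}{\mathbb P}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\dist}{\operatorname{dist}}

\title{Degree of isotopies between real plane algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given two nonsingular real plane curves of degree $d$ with isotopic
real parts, what degree is needed to deform one into the other through
algebraic curves without real singular points? The known upper bound,
due to Nabutovsky, is $\exp(c\,d^{\beta d^2})$. We prove the bound
$60\,d\log d+O(d)$, for compact affine curves as well as for projective
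curves. It is optimal up to the logarithmic factor. For curves whose
nests have bounded depth we obtain the optimal order $O(d)$.
\end{abstract}

\section*{Introduction}

All polynomials are real. A form in $x_0,x_1,x_2$ is called
{\it regular} if its curve has no real singular points. The constants
implied by $O(\cdot)$ are absolute.

\medskip
{\bf The problem and the main result}. Two nonsingular plane curves of
degree $d\le4$ with isotopic real parts are rigidly isotopic, that is,
joined by a path of nonsingular curves of degree $d$. This fails already
for $d=5$ \cite{Ro}, and subtler counterexamples of degree $7$ were found
by Marin and Fiedler (see \cite{DK}). All obstructions disappear if the
degree may grow: one multiplies both equations by a power of
$Q=x_0^2+x_1^2+x_2^2$ and approximates a smooth isotopy by a polynomial
one. The problem is to find how fast the degree must grow. Let $D(d)$ be
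the least degree which suffices for all pairs of isotopic curves of
degree $d$, either compact ones in $\R^2$ or arbitrary ones in $\RP$.

This problem was studied by Nabutovsky. He showed in \cite{N1} that for
hypersurfaces of dimension $\ge5$ the corresponding degree has no
recursive bound, even for unknotted spheres. For compact curves in
$\R^2$ he proved in \cite{N2} that
$$D(d)\le\exp\bigl(c\,d^{\,\beta d^2}\bigr)$$
with absolute constants $c,\beta$. We know of no later improvement.
Estimates coming from approximation theory, such as those of \cite{LS},
involve the distance to the discriminant and not just the degree. We
prove (Theorem \ref{t1}, section \ref{sec-main}) that, in both the affine
and the projective case,
$$d\le D(d)\le 60\,d\log d+O(d)\ .$$

More precisely, give an empty oval {\it height} $1$, and any other oval
height one more than the largest height of an oval inside it. If the
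curves have $N_h$ ovals of height $h$, and $H\le d/2$ is the largest
height, then it is enough to take the degree
\begin{equation}
O(d)+10\sum_{h=1}^H\sqrt{N_h}\ \le\ 60\,d\log H+O(d)\ .\label{e0}
\end{equation}

{\bf Idea of the proof}. We deform each curve to a normal form which
depends only on its isotopy type. The normal form is a product with one
factor of degree $O(\sqrt{N_h})$ for each height $h$, the ovals of this
factor being very small.

First we thread all components of the curve by one thin oval of degree
$O(d)$. The union is a connected nodal curve, and the given curve
deforms to one of its smoothings in the sense of Brusotti \cite{Br}. Then
the ovals are taken out one at a time, from the inside outwards: a thin
slit is swept across the interior of an oval until it cuts off only a
small circle. What remains is again a smoothing of {\it the same} nodal
curve. For this reason the degrees spent on different ovals do not add
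up.

Two auxiliary estimates are needed. The first is $N_h\le36d^2/h^2$
(Proposition \ref{p-nest}), which gives the inequality in (\ref{e0}). It
is obtained by releasing one of the generic points which determine an
auxiliary curve and applying B\'ezout's theorem; for complex curves such
a device is used in \cite{Xu,Sh}. The second says that $n$ points lie on
a connected curve of degree $O(\sqrt n)$ (Proposition \ref{p-conn}), and
it provides the thin oval. Connected auxiliary curves are classical in
this subject \cite{Vi,DK}, but the rational ones \cite{IKS} have degree
about $n/3$, which is too large for our purpose.

\begin{remark}
We do not know whether the logarithm can be removed. It comes only from
the degree of the normal form; all other steps cost $O(d)$.
\end{remark}

\section{Elementary isotopies}

\subsection{Regular forms, diagrams and smoothings}\label{sec-diag}

We regard forms as functions on the unit sphere. Then multiplication by
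$Q$ is invisible, and forms whose degrees have the same parity can be
added. Signs of odd forms are read on local lifts to the sphere. Let
$V(F)\subset\RP$ be the zero set of $F$. We write $F\sim_DG$ if $F$ and
$G$ are joined by a path of regular forms of degree $\le D$. Such a path
induces an ambient isotopy of the zero sets.

A regular form is {\it normalized} if it is odd, or if it is even and
positive on some one-sided loop. One of the forms $\pm F$ is normalized,
and this property is preserved by $\sim$. A {\it circle} is a normalized
quadratic form with nonempty zero set.

A {\it diagram} is a form $N$ all of whose real singular points are nodes
with real branches. Let $\deg N=e$. Two generic polars of $N$, freed from
their common factor, define a complete intersection containing these
nodes. Hence the nodes impose independent conditions on forms of degree
$\ge2e$. For a form close to $N$, each node continues to a nondegenerate
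critical point. By independence, the critical values are part of a
coordinate system near $N$ in the space of forms of degree $3e$ (or
higher). So the regular forms in a small coordinate cube fall into
connected sets indexed by the signs of the critical values. These sets,
and their elements, are called {\it smoothings} of $N$. Changing one sign
is a {\it flip}. Near a node a smoothing looks like a hyperbola, and a
short segment through the critical point which joins its two branches is
called the {\it neck}.

If a diagram is deformed and its nodes persist, with no new ones
appearing, then the corresponding smoothings are equivalent under
$\sim_{3e}$. The next lemma allows one to pass through tangencies as
well.

\begin{lemma}\label{l-prod}
Let $A_t,B_t,U_t$, $0\le t\le1$, be continuous families of forms, with
$A_t,B_t$ regular and $U_t$ of the parity of $A_tB_t$. Assume that at
each common zero of $A_t,B_t$ one has $U_t\ne0$ and, if
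$\nabla A_t=c\nabla B_t$ there, $cU_t>0$. Then $A_tB_t-\delta U_t$ is
regular for all $t$ and all small $\delta>0$.
\end{lemma}

\begin{proof}
Otherwise there are points and values of $t$, with $\delta\to0$, at which
$AB=\delta U$ and $B\nabla A+A\nabla B=\delta\nabla U$. A subsequence
converges to a common zero of $A$ and $B$. Divide the second equation by
$|A|+|B|\ge\sqrt{\delta|U|}$. In the limit we get
$a\nabla A+b\nabla B=0$ with $(a,b)\ne0$ and $abU\ge0$. Both gradients
are nonzero, so $ab\ne0$, and $c=-b/a$ satisfies $cU<0$. This is a
contradiction.
\end{proof}

\subsection{Thin ovals associated with algebraic arcs}

A compact embedded arc $\gamma\subset\RP$ has {\it degree} $\le e$ if it
consists of nonsingular zeros of a form $Z$ of degree $\le e$, called a
{\it carrier}. Nothing is required of $V(Z)$ away from $\gamma$. An
isotopy of arcs has degree $\le e$ if the time interval is a finite union
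of closed intervals, on each of which the carriers can be chosen
continuously.

\begin{lemma}\label{l-thin}
Let $\gamma$ be an arc of degree $\le e$. There is a regular form $T$ of
even degree $\le4e$ such that $\{T\le0\}$ is a disc arbitrarily close to
$\gamma$. In coordinates near $\gamma$ in which the carrier is $y=0$, it
equals, up to a positive factor,
\begin{equation}
y^2+\eps S(x,y)\ .\label{e1}
\end{equation}
Here $\eps>0$ is arbitrarily small, $S$ does not depend on $\eps$, and
$S(x,0)$ has two simple zeros, close to the ends of $\gamma$, and is
negative between them. Along an isotopy of degree $\le e$, suitably
reparametrized, $T$ can be chosen continuously.
\end{lemma}

\begin{proof}
{\bf Step 1}. Fix a small $\tau>0$, and parametrize the branch of the
carrier $Z$ by $x$ so that $\gamma=[0,1]$. Call an even form $S$
{\it admissible} if $S<0$ on $[\tau,1-\tau]$, $S_x<0$ on $[-\tau,\tau]$,
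$S_x>0$ on $[1-\tau,1+\tau]$, and $S>0$ on
$V(Z)\setminus(-\tau,1+\tau)$. We claim that there is an admissible form
of degree $2\deg Z$.

Assume first that $Z$ is irreducible of degree $e$. By the Weierstrass
theorem there is an admissible form $\Phi$ of some degree $2k$. We lower
its degree modulo norms (cf.\ \cite{Wi}). Let $\nu:X\to Z$ be the
normalization of the complex curve, $g$ its genus, and $\Delta$ the
conductor divisor. The function $\varphi=\Phi/Q^k$ on $X$ has two simple
real zeros $a,b$ and no other real zeros or poles. Thus
$$\operatorname{div}\varphi=a+b+E+\overline E\ ,\qquad\deg E=-1\ ,$$
where $E$ has no real points. The line bundle
$M=\nu^*\ko(e)(-\Delta)=K_X\otimes\nu^*\ko(3)$ satisfies
$\deg M(E)=2g-3+3e\ge2g$. So a basis $\psi_j$ of $H^0(M(E))$ has no
common zeros. The product $\varphi\sum\psi_j\overline{\psi_j}$ is a real
holomorphic section of $\nu^*\ko(2e)(-2\Delta)$, hence the restriction of
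a real form $S_0$ of degree $2e$. This form vanishes at the singular
points of $Z$. At the other points of $V(Z)$ it has the sign of
$\varphi$, and $a,b$ are simple zeros. Since $a,b$ can be taken to be the
ends of $\gamma$, and $\tau$ as small as we wish, it remains to add a
small positive constant to $S_0$.

In general $Z=Z_1Z_2$, where $Z_1$ is irreducible and $Z_2$ has no zeros
on $\gamma$. Then multiply the form $S_0$ constructed for $Z_1$ by
$Z_2^2$ before adding the constant.

{\bf Step 2}. Put $T=Z^2+\eps S$. For small $\eps$ it is positive outside
a given neighborhood of $[-\tau,1+\tau]$. Inside, with $y=Z$, it is
strictly convex in $y$, and $\eps^{-1}\min_yT$ tends to $S(x,0)$ in
$C^1$. Hence $T$ is regular and $\{T\le0\}$ is a disc.

{\bf Step 3}. In a continuous family of arcs and carriers, the form $S$
constructed for $t=t_0$ keeps its sign pattern for nearby $t$. After a
small correction, depending continuously on $t$, its two zeros are exactly
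the ends of $\gamma_t$. Forms with this sign pattern and with simple
zeros at the ends make up a convex set. So a partition of unity in $t$
gives a continuous family $S_t$. When a carrier $Z_1Z_2$ is replaced by
$Z_1Z_2'$, take $S$ constructed for $Z_1Z_2Z_2'$ and use
$Z_1^2\bigl((1-s)Z_2^2+sZ_2'^2\bigr)+\eps S$, $0\le s\le1$.
\end{proof}

We call $T$ a {\it thin oval} of $\gamma$, and the two zeros of $S(x,0)$
its {\it tips}. Away from the tips, $V(T)$ consists of two arcs
$C^1$-close to $\gamma$. If $|T_y|\le K|T_x|$ at a point of $V(T)$, with
$K$ fixed, then (\ref{e1}) gives $y=O_K(\eps)$, and then $S=O_K(\eps)$
(here the constants also depend on $S$). This yields the following
property.
\begin{itemize}
\item[($*$)] A fixed smooth curve transverse to $\gamma$ can be tangent
to a sufficiently thin oval $T$ only near a tip. At such a point $T$
increases along the carrier in the direction away from $\gamma$.
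\end{itemize}

A {\it bridge} of a regular form $C$ is an arc $\gamma$ which meets
$V(C)$ exactly at its two ends, transversally. Prolong it slightly at
both ends and take a thin oval $T$. The diagram $CT$ has two nodes near
each end. Denote by $C_\gamma$ any of the four smoothings in which the
two nodes of each pair get opposite signs. In such a smoothing the piece
of $V(T)$ around a tip becomes a zigzag in one of the strands, so that
$V(C_\gamma)$ is obtained from $V(C)$ by surgery along $\gamma$. If
$\deg C\le e$, an isotopy of bridges of degree $\le e$ takes each choice
of $C_{\gamma_0}$ to a choice of $C_{\gamma_1}$, and these are equivalent
under $\sim_{O(e)}$.

\subsection{Local isotopies}

The next lemma is a parametric form of the gluing of local models
\cite{Vi}. Let $f$ be one of the forms $y$, $xy$, $x^2+y^2$. Let $N$ be a
form of degree $e$ with no real singular points except possibly $p$, such
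that $N=f+\text{(higher terms)}$ in affine coordinates centered at $p$. A
{\it model} is a polynomial $g(x,y)$ without real singular points whose
leading form is $fh$, with $h>0$ off the origin. Put $m=\deg g$. A family
of forms $N_\lambda$ of degree $e+\deg h$ has {\it type} $g$ if,
coefficientwise,
$$N_\lambda\to Nh\ ,\qquad
\lambda^{-m}N_\lambda(\lambda x,\lambda y)\to g(x,y)
\qquad\text{as }\lambda\to+0\ .$$

\begin{lemma}\label{l-model}
A family of type $g$ is regular for small $\lambda$. Suppose that the
projective curves defined by models $g,g'$ are related by an isotopy of
$\RP$ fixed on the line at infinity. Then any families of these types
satisfy $N_\lambda\sim_{e+k}N'_\lambda$ for small $\lambda$, where $k$
depends only on $g$ and $g'$.
\end{lemma}

\begin{proof}
Let $r$ be the distance to $p$. We have $|\nabla(fh)|\ge cr^{m-1}$ with
$c>0$. The coefficients of $N_\lambda$ in degree $j<m$ are at most a
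constant times $\lambda^{m-j}$, and those in degree $>m$ are bounded.
Hence $\nabla N_\lambda\ne0$ for $R\lambda\le r\le r_0$, with $R$ large
and $r_0$ small. For $r\le R\lambda$ regularity follows from that of $g$,
and for $r\ge r_0$ from that of $Nh$. The argument is uniform in compact
families. In particular, two families of the same type are joined by a
segment of regular forms.

Multiplication of $N_\lambda$ by the positive form $\lambda^2+x^2+y^2$
multiplies the type by $1+x^2+y^2$. We claim that, after several such
multiplications, $g$ and $g'$ are joined by a path of models. Regard them
as functions on the sphere. Transport $g$ by the isotopy, and then join
the result to $g'$ by a segment; the two functions have the same zeros
and signs. Approximate this path in $C^1$ by a path of forms with the
same ends. Correct it slightly, so that the forms vanish exactly at the
zeros of $f$ on the line at infinity. After one more multiplication by
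$1+x^2+y^2$ we get models $g_s$ of some degree $m$ with leading forms
$fh_s$. The families
$$Nh_s+\lambda^m(g_s-fh_s)(x/\lambda,y/\lambda)$$
have types $g_s$ and give the required path.
\end{proof}

\begin{lemma}\label{l-moves}
Let $C$ be a regular form of degree $e$. The following equivalences hold
in degree $O(e)$.

(1) If $T$ is a thin oval of a short segment crossing $V(C)$, then the
smoothings of $CT$ with opposite signs at the two nodes are equivalent to
$C$.

(2) If $C$ is a smoothing of a diagram and $\gamma$ is its neck at a
node, then every $C_\gamma$ is equivalent to the flip of $C$ at this
node.

(3) Let $p\in V(C)$, and let $\gamma$ be a bridge lying on a round circle
of small radius $\lambda$ whose center is at distance $o(\lambda)$ from
$p$. Then every $C_\gamma$ is equivalent to $CO$, where $O$ is a small
circle near $p$ whose disc misses $V(C)$. The isotopy takes the small
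component of $C_\gamma$ to $O$.

(4) Let $N$ be a form of degree $e$ whose only real singular point has
lowest term $x^2+y^2$. Then, for small $\lambda$,
$$N-\lambda^2\ \sim_{e+2}\ (N+\lambda^2)(x^2+y^2-\lambda^2)\ .$$
\end{lemma}

\begin{proof}
In (1) and (3) take $N=C$ and $f=y$. In (2) smooth all the other nodes to
obtain $N$ with $f=xy$; we may assume that $C=N-\lambda^2$. As the thin
ovals we may use, respectively,
$$x^2+\eps(x^2+y^2-\lambda^2),\qquad(x-y)^2+\eps(x^2+y^2-8\lambda^2),$$
$$(x^2+y^2-\lambda^2)^2-\eps\lambda^3(2y+\lambda)\ ,$$
the last one shifted by $o(\lambda)$. For small $\lambda$ the nodes
persist while $\eps$ grows to a fixed absolute value. The product with
$C$ is then a diagram $N_\lambda$ whose rescaled limit $g_0$, of degree
$m=3,4,5$, has the same $2,4,4$ nodes. Choose a polynomial $U$ of degree
$<m$ with the required signs at these nodes. As in the proof of Lemma
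\ref{l-model}, for some $\delta_0$ depending only on $g_0$ and $U$, the
forms $N_\lambda-\delta\lambda^mU(x/\lambda,y/\lambda)$,
$0<\delta\le\delta_0$, are regular for small $\lambda$. So the smoothing
is equivalent to a family of type $g_0-\delta_0U$. This model is
isotopic, respectively, to
$$y\ ,\qquad xy+1\ ,\qquad y\,\bigl(x^2+(y+2)^2-1\bigr)\ .$$
Only finitely many models occur, and Lemma \ref{l-model} applies with an
absolute $k$.

In (4), the right-hand side and $(N-\lambda^2)(x^2+y^2+\lambda^2)$ have
the same type.
\end{proof}

\begin{lemma}\label{l-grow}
Let $C$ be a regular form and $\gamma$ an arc, both of degree $\le e$.
Assume that $\gamma$ meets $V(C)$, only transversally and not at its
ends. If $T$ is a sufficiently thin oval of $\gamma$, then
$C\sim_{O(e)}C'$ for some smoothing $C'$ of $CT$.
\end{lemma}

\begin{proof}
Let $\gamma_0$ be a very short subarc around a point
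$p\in\gamma\cap V(C)$. Interpolating between the carrier and its linear
part at $p$, we deform $\gamma_0$ into a segment. So Lemma
\ref{l-moves}(1) holds for a thin oval $T_0$ of $\gamma_0$. Let subarcs
$\gamma_t$ grow from $\gamma_0$ to $\gamma$, with thin ovals $T_t$.

The set $\gamma\cap V(C)$ lies in a complete intersection of curves of
degree $\le e$. Hence there is a form $U$ of degree $O(e)$, of the parity
of $C$, which vanishes at $p$ and, at every other point of this set, has
the sign of the derivative of $C$ along $\gamma$ in the direction away
from $p$. We may assume that $U$ changes sign along $V(C)$ at $p$: add
the product of a linear form vanishing at $p$ and a form vanishing at the
other points only. By ($*$), Lemma \ref{l-prod} applies to
$CT_t-\delta U$. This path starts at the smoothing of Lemma
\ref{l-moves}(1) and ends at a smoothing of $CT$.
\end{proof}

\section{Nests and connected curves}

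\subsection{Bound for the number of ovals of given height}

\begin{proposition}\label{p-nest}
A regular form $F$ of degree $d$ has at most $36d^2/h^2$ ovals of height
$h$.
\end{proposition}

\begin{proof}
Suppose that there are $k\ge1$ such ovals. They bound disjoint closed
discs $\Delta_1,\dots,\Delta_k$, and $d\ge2h$. Put
$m=\lceil2d/h\rceil-3\ge1$ and $n=m(m+3)/2$. Since $n-1\le m^2$ and
$m\le2d/h$, it suffices to prove that $k-n+1\le8m^2$, and we may assume
that $k\ge n$.

Choose generic points $p_i\in\Delta_i\setminus V(F)$, each surrounded by
$h$ ovals lying in $\Delta_i$. A set $I$ of $n$ indices determines a
nonsingular curve $Z_I$ of degree $m$ through the points $p_i$, $i\in I$.
A set of $n-1$ indices determines a generic pencil. Call its base points
and the singular points of its members {\it special}. There are at most
$m^2+3(m-1)^2\le4m^2$ of them.

Fix $I$. If the component of $V(Z_I)$ through $p_i$ leaves $\Delta_i$,
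then $Z_I$ meets $F$ at least $2h$ times in $\Delta_i$, counted with
multiplicity. By B\'ezout's theorem this happens for at most
$md/2h\le n/2$ indices $i\in I$. For each other $i\in I$ the component is
an oval bounding a closed disc in $\Delta_i$. This disc contains a
special point of the pencil determined by $I\setminus\{i\}$. Indeed, if
it contains no base point, then the pencil maps it to
${\mathbb R}{\mathbb P}^1$. The map lifts to a real function which is
constant on the boundary, and so it has a critical point.

Counting such pairs $(I,i)$ in two ways, we get
$$\binom kn\frac n2\le\binom k{n-1}4m^2\ ,$$
that is, $k-n+1\le8m^2$.
\end{proof}

\subsection{Connected curves through given points}

\begin{proposition}\label{p-conn}
Let $p_1,\dots,p_n$ be generic points of a closed round disc
$B\subset\R^2$. There is a nonzero polynomial $P$ of degree at most
$m=\lceil26\sqrt n\,\rceil$ such that they all lie in one connected
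component of $B\cap\{P=0\}$.
\end{proposition}

\begin{proof}
{\bf Step 1}. Let $L$ be the space of polynomials of degree $\le m$
vanishing at all $p_i$. For $0\ne P\in L$ define a graph $\Gamma(P)$. Its
positive vertices are the components of $B\cap\{P\ge0\}$, and its
negative vertices are those of $B\cap\{P\le0\}$. Each component of
$B\cap\{P=0\}$ is an edge joining the two vertices which contain it. By
the Mayer--Vietoris sequence, $\Gamma(P)$ is a tree. Let $\Gamma_0(P)$ be
the smallest subtree containing the edges through $p_1,\dots,p_n$, and
let $w(P)$ be the number of its edges. We have to find $P$ with $w(P)=1$.

If $P'\in L$ is close to $P$, then each of the three sets for $P'$ lies
in a small neighborhood of the corresponding set for $P$. This gives a
morphism $\Gamma(P')\to\Gamma(P)$ which respects the signs and the edges
through the points $p_i$. The image of $\Gamma_0(P')$ is connected, so it
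contains $\Gamma_0(P)$. Therefore $w(P')\ge w(P)$, and in the case of
equality $\Gamma_0(P')\to\Gamma_0(P)$ is an isomorphism.

{\bf Step 2}. By Step 1, to bound $w$ from above we may take $P$ generic,
hence defining a nonsingular projective curve. At most $2m$ edges meet
$\partial B$. Any other edge of $\Gamma_0(P)$ is an oval whose closed
disc contains some $p_i$. Ovals of equal height bound disjoint discs, so
Proposition \ref{p-nest} gives
\begin{equation}
w(P)\le2m+\sum_{h\ge1}\min\Bigl\{n,\frac{36m^2}{h^2}\Bigr\}
\le2m+12m\sqrt n<\frac{(m+1)(m+2)}2-n\le\dim L\ .\label{e2}
\end{equation}

{\bf Step 3}. Assume that $w\ge2$ on the whole unit sphere of $L$. Take
the first $j$ such that $p_j$ and $p_1$ lie on different edges. Let
$s(P)$ be the sign of the first vertex on the path from the edge of $p_1$
to the edge of $p_j$. Then $s(-P)=-s(P)$, and by Step 1, $s$ is locally
constant on each level set of $w$. Put $A_k^\pm=\{w=k,\ s=\pm\}$. The
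functions
$$P\mapsto\dist(P,A_k^-)-\dist(P,A_k^+)\ ,$$
where $k$ runs over the values of $w$, are continuous and odd, and the
$k$-th function has no zeros on $\{w=k\}$. By (\ref{e2}) there are fewer
than $\dim L$ of them. This contradicts the Borsuk--Ulam theorem.
\end{proof}

\begin{lemma}\label{l-arc}
Let $F$ be a diagram of degree $\le e$ with at most one node. There is an
arc of degree $\le c_0e$, with $c_0$ absolute, which is transverse to
$V(F)$, avoids the node, has its ends off $V(F)$, and meets every
component of every smoothing of $F$. If $F$ is even, the arc can be
chosen in a prescribed affine chart.
\end{lemma}

\begin{proof}
In the chart choose two generic points in each component of
$\RP\setminus V(F)$. By Harnack's bound there are $O(e^2)$ points. Let
$P$ be given by Proposition \ref{p-conn}, with $m=O(e)$; we may assume
that $P$ is reduced. For small $\eta>0$, the polynomial
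$W=P^2+P_x^2+P_y^2-\eta$ vanishes along a small loop around each singular
point of $P$ in $B$, and these loops are transverse to $\{P=0\}$. Add a
small positive multiple of $(x^2+y^2)^{m+1}$ to $P$ and to $W$, and
perturb generically. The product of the resulting polynomials is a
diagram whose zero set lies in the chart. One connected component of this
zero set passes close to all the chosen points. If $F$ is odd, multiply
the diagram by a generic line meeting this component.

A flip at a node between two different loops of a smoothing merges them.
So some smoothing turns the chosen component into a single loop. This
loop visits all components of $\RP\setminus V(F)$, and hence meets all
ovals of the smoothings of $F$. For odd $F$ it also meets the one-sided
component, because the line does. Put the loop in general position and
delete a short piece from it.
\end{proof}

For a regular form $F$ of degree $\le e$, a sufficiently thin oval $T$ of
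such an arc is called {\it connecting}. The diagram $FT$ then has degree
$O(e)$ and connected zero set.

\section{Isotopies between smoothings of a diagram}

\subsection{Extraction of ovals. Connected smoothings}

\begin{lemma}\label{l-sweep}
Let $C$ be an irreducible regular form of degree $e\ge3$. Let
$\gamma_0,\gamma_1$ be disjoint straight bridges which, together with two
arcs of $V(C)$, bound a closed disc $R$ whose interior misses $V(C)$.
Then $\gamma_0$ and $\gamma_1$ are joined by an isotopy of bridges of
degree $O(e)$, inside an arbitrarily small neighborhood of $R$.
\end{lemma}

The proof is given in section \ref{sec-sweep}. A smoothing can always be
represented by an irreducible form, so the lemma applies to smoothings.

\begin{proposition}\label{p-extr}
Let $C$ be a smoothing of a diagram of degree $e$. Assume that the neck
at a node $v$ joins an empty oval $\omega$ of $C$ to another component,
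and let $C'$ be the flip of $C$ at $v$. Then $C\sim_{O(e)}C'O$, where $O$
is a circle whose disc misses $V(C')$, and the isotopy takes $\omega$ to
$O$.
\end{proposition}

\begin{proof}
Let $\gamma_0$ be the neck of $C'$ at $v$. Together with an arc of
$V(C')$ it bounds a disc $\Delta$, close to the disc of $\omega$, whose
interior misses $V(C')$. By Lemma \ref{l-moves}(2),
$C\sim_{O(e)}C'_{\gamma_0}$.

Take a point outside $\Delta$ on the line of $\gamma_0$. The projection
from this point lifts to a real function on $\Delta$ which is constant on
$\gamma_0$, and so has an extremum on the curved part of
$\partial\Delta$. Hence this part contains a point $p$ where $\Delta$ is
convex with nonzero curvature. Let $\gamma_1$ be a short chord of
$\Delta$ parallel to the tangent at $p$. Move $\gamma_0$ to $\gamma_1$ by
Lemma \ref{l-sweep}. Then bend $\gamma_1$ into $\Delta$, through circular
arcs with the same ends, until it becomes a half-circle. During these
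isotopies $\omega$ follows the boundary of the part of $\Delta$ which the
bridge cuts off around $p$. It remains to apply Lemma \ref{l-moves}(3).
\end{proof}

Call a smoothing {\it simple} if it is normalized and has exactly one
component.

\begin{proposition}\label{p-exch}
Let $N$ be a diagram of degree $e$ with $V(N)$ connected. Then any two
simple smoothings $J,J'$ of $N$ satisfy $J\sim_{O(e)}J'$.
\end{proposition}

\begin{proof}
Suppose that the necks of a smoothing $C$ at two nodes are sides of a
disc as in Lemma \ref{l-sweep}. By that lemma and Lemma \ref{l-moves}(2),
the flips of $C$ at these two nodes are equivalent. We join $J$ to $J'$
by a chain of such steps.

Let $e$ be even. Since $V(N)$ is connected and a normalized smoothing
exists, the components of $\{N<0\}$ are discs. Take them as the vertices
of a graph whose edges are the nodes. The negative set of a smoothing
consists of these discs, joined by bands along some set of edges. The
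smoothing is simple if and only if this set is a spanning tree. Any two
spanning trees are related by a sequence of exchanges, each of which adds
an edge $v$ and removes another edge $v'$ of the resulting cycle. Let $C$
be the smoothing which has both bands. Its necks at $v,v'$ cut
$\{C\le0\}$ into two discs, and either of them serves as $R$.

Let $e$ be odd, and let $J,J'$ differ at a node $v$. Cutting $\RP$ along
$V(J)$ gives a disc whose boundary is glued antipodally. The neck at $v$
is a chord of this disc, and it cuts off a part containing no antipodal
pair. So the flip $C$ of $J$ at $v$ has two components, a one-sided one
and an oval around this part. As $J'$ is connected, $C$ differs from $J'$
at some node $v'\ne v$ whose neck joins these two components. The necks
at $v,v'$ cut the annulus between the components into two quadrilaterals.
One of them has no antipodal pair on its outer side, and it serves as
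$R$. The flip of $C$ at $v'$ is simple and differs from $J'$ at fewer
nodes than $J$ does. We conclude by induction.
\end{proof}

\begin{proposition}\label{p-std}
Let $F$ be a normalized regular form of degree $d$ with
$V(F)\ne\emptyset$, and let $T$ be a connecting oval. Then $FT$ has a
simple smoothing. Every simple smoothing is equivalent under
$\sim_{O(d)}$ to a line if $d$ is odd, and to a circle if $d$ is even.
\end{proposition}

\begin{proof}
We work with forms $F$ of degree $\le e=d+2$, and all equivalences are in
one degree $O(e)$. By Lemma \ref{l-grow}, $FT$ has a normalized
smoothing. If it has several components, then one of them is an empty
oval, and since $V(FT)$ is connected, some neck joins this oval to
another component. By Proposition \ref{p-extr} the flip is again
normalized. Repeating this, we reach a simple smoothing. By Proposition
\ref{p-exch} its class $\kappa(F,T)$ does not depend on the choices.

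{\bf Step 1}. The class does not depend on $T$. Let $T'$ be another
connecting oval. We may put the two arcs in general position and make
both ovals thinner, since the nodes persist. Let $J_\delta=FT-\delta U$
be a simple smoothing. The nodes of $J_\delta T'$ persist when $\delta$
and the parameter $\eps$ of $T'$ range independently over small positive
values. For $\eps\ll\delta$, Lemma \ref{l-grow} gives a smoothing of
$J_\delta T'$ which is equivalent to $J_\delta$, and hence is connected
and normalized. Taking $\delta\ll\eps$, we see that it is a simple
smoothing of $FTT'$. The same holds with $T,T'$ interchanged. Proposition
\ref{p-exch}, applied to $FTT'$, gives $\kappa(F,T)=\kappa(F,T')$.

Thus $\kappa(F)$ is well defined. It is locally constant in $F$, because
one oval $T$ serves for all nearby forms. If $V(F)$ is connected, then
$\kappa(F)$ is the class of $F$ by Lemma \ref{l-grow}.

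{\bf Step 2}. Let $F_+,F_-$ be normalized forms with nonempty zero sets,
lying on the two sides of a form $F_0$ whose only real singular point is
a node. We claim that $\kappa(F_+)=\kappa(F_-)$.

If the node has real branches, apply Lemma \ref{l-arc} to $F_0$ and take
a thin oval $T$ of the arc. It is connecting for both $F_\pm$. Simple
smoothings of $F_\pm T$ are simple smoothings of $F_0T$, and Proposition
\ref{p-exch} applies.

If the node is isolated, let $F_+$ be the form with the extra oval. By
Lemma \ref{l-moves}(4), applied to $F_0$ or $-F_0$, we have
$F_+\sim_eF_-O$ with a small circle $O$. Let $T$ be connecting for $F_-$.
Its arc visits the component of $\RP\setminus V(F_-)$ containing $O$.
Inside this component deform $O$, through ellipses, into a thin oval $T'$
of a short segment crossing the arc. Then $T$, made thin enough, is
connecting for $F_-T'$. The argument of Step 1 gives a simple smoothing
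of $F_-TT'$ in the class $\kappa(F_-)$. Hence
$\kappa(F_+)=\kappa(F_-T')=\kappa(F_-)$.

{\bf Step 3}. For odd $d$, join $F$ to a linear form by a generic path of
forms of degree $d$. The zero sets are nonempty along the path, and
$\kappa$ is constant by Steps 1 and 2. For even $d$, we may assume that
$F$ is a Morse function on $\RP$ with distinct critical values. The forms
$F+t$, $t\ge0$, are positive on a fixed one-sided loop. So $\kappa$ is
constant until the last oval vanishes. Just before that moment, $F+t$ is
equivalent to a circle by Lemma \ref{l-moves}(4).
\end{proof}

\subsection{Proof of Lemma \ref{l-sweep}}\label{sec-sweep}

Let $\alpha_1,\alpha_2$ be the sides of $R$ lying on $V(C)$. All four
angles of $R$ are less than $\pi$, since $V(C)$ does not enter $R$.

{\bf Step 1}. We first move the path $\alpha_1\cup\gamma_0\cup\alpha_2$
across $R$ through piecewise algebraic paths. Take a point $o\notin R$ on
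the line of $\gamma_1$. After a small displacement of $\gamma_0$,
$\gamma_1$ and $o$, the pencil of lines through $o$ still contains the
line of $\gamma_1$ and is otherwise generic with respect to $V(C)$ and
$\gamma_0$. The connected components of the intersections of $R$ with
these lines are the points of a tree with root $\gamma_1$. Its other ends
are convex points of tangency or corners of $R$, so there are at most
$e(e-1)+2\le e^2$ of them. Its branch points are trivalent, and they are
the segments which touch $\partial R$ at a concave point.

By a {\it chord} we mean a segment in $R$ which meets $\partial R$ only
at its ends, transversally. At each moment several chords will cut off
pieces of $R$. Let $R'$ be the remaining disc, which contains $\gamma_1$,
and let $\beta$ be the closure of $\partial R'\setminus\gamma_1$. We
clear the tree from its ends towards the root. At an end, a short segment
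enters $R$ from outside. Along an edge, the chord moves in the pencil. At
a branch point, we first clear the subtree with more ends and leave its
chord waiting, then clear the other subtree, and then fuse the two
chords. Because of this order, at most $1+\log_2e^2$ chords are present
at any time.

The fusion is done as follows. Let the branch point be a segment $[a,c]$
touching $\partial R$ at $b$. Shift $a$ and $c$ slightly along
$\partial R$, to the side of this segment opposite to the arc of
$\partial R$ near $b$. We obtain a nondegenerate triangle in $R$ whose
sides are chords. They are isotopic, through chords, to the segments
representing the three adjacent edges of the tree. Move the two waiting
chords to their sides of the triangle, say $[u,v]$ and $[v,w]$. Slide the
end $v$ of the first chord along the second one to $w$, and then a little
further along $\partial R$. Now $[v,w]$ does not meet $R'$ and is
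discarded. The remaining chord is returned to the pencil. We stop when a
single chord $\gamma_1'$ is left, close to $\gamma_1$.

{\bf Step 2}. Next we make the paths $\beta$ algebraic. Call the
following arcs {\it walls}: the chords and $\gamma_0$, slightly prolonged
at both ends, and $\alpha_1,\alpha_2$, slightly prolonged beyond
$\gamma_0$. Throughout Step 1 the walls meet $R'$ only in $\beta$. Their
ends stay away from $R'$, except for the two ends of $\beta$ on
$\gamma_1$. All corners of $R'$ are convex with nonzero angle. Hence
there is a vector field $\xi$ near $\beta$, continuous in time, which
points into $R'$ and is transverse to every wall at its points on
$\beta$.

Let $T_i$ be thin ovals of the walls; for straight walls we take
ellipses. Away from the ends of $\beta$, in a narrow collar of $\beta$,
each set $\{T_i\le0\}$ is a thin band transverse to $\xi$. Follow a
trajectory of $\xi$ beyond the last band which it crosses. There all
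$T_i$ are positive, and those which are small increase. So, for small
$\delta>0$, the equation
\begin{equation}
\prod_iT_i=\delta\label{e3}
\end{equation}
has exactly one solution on the trajectory just beyond this band, and it
is simple. Near an end of $\beta$ only the oval of $\alpha_j$ vanishes,
and the curve (\ref{e3}) follows it to its tip, where it crosses $V(C)$
transversally. Elsewhere the ovals of $\alpha_1,\alpha_2$ keep the
resulting arc off $V(C)$. So this arc is a bridge with carrier
(\ref{e3}), of degree $O(e)+O(\log e)$, and it varies continuously. The
factor $T_i$ of a wall which does not meet $R'$ is inserted or deleted by
means of the family $(1-s)T_i+s$.

{\bf Step 3}. It remains to join $\gamma_0$ to the first of these
bridges. Let $T_0$ be the ellipse of the wall $\gamma_0$. Move
$\gamma_0$, through arcs of conics, to the side of $V(T_0)$ which faces
$R$. Introduce the walls $\alpha_1,\alpha_2$ as short arcs of $V(C)$
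behind this ellipse, with much thinner ovals $T_1,T_2$, and let them grow
to their full length. Consider the moments when the tip of $T_j$ passes
through the chosen side of $V(T_0)$. By ($*$), the gradients of $T_0$ and
$T_j$ are never opposite at their common zeros there. So there is a
direction in which both increase, and the arc (\ref{e3}) stays smooth, as
in Step 2. Both forms increase along $V(C)$ at their zeros there, so the
arc stays transverse to $V(C)$.

The same procedure, in reverse order, joins the last bridge of Step 2 to
$\gamma_1'$. Finally, $\gamma_1'$ moves to $\gamma_1$ in the pencil.
\qed

\section{Degree of an isotopy}

\subsection{Isotopies of projective and affine curves}\label{sec-main}

\begin{theorem}\label{t1}
There is an absolute constant $c$ with the following properties.

(1) Let $F,G$ be regular forms of degree $d$ such that $V(F)$ and $V(G)$
are isotopic in $\RP$, and let $N_h$ be the number of their ovals of
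height $h$. Then, for some $k$ with
\begin{equation}
d+2k\le cd+10\sum_h\sqrt{N_h}\ ,\label{e4}
\end{equation}
the curves $FQ^k=0$ and $GQ^k=0$ are joined by a path of curves of degree
$d+2k$ without real singular points.

(2) Two isotopic compact curves in $\R^2$, given by polynomials of degree
$\le d$ with nonzero gradient on the curves, are joined by an isotopy
through such curves whose degree is at most the right-hand side of
(\ref{e4}).

If all heights are at most $H\ge1$, then the right-hand side of
(\ref{e4}) does not exceed $60\,d\log H+(c+60)d$.
\end{theorem}

\begin{remark}
Real forms with imaginary singular points make up a set of codimension
$\ge2$. So statement (1) means that nonsingular small perturbations of
$FQ^k$ and $GQ^k$ are rigidly isotopic in the usual sense.
\end{remark}

\subsection{Towers of small ovals}

Let $A\subset\RP$ consist of $n$ points, and put
$m=2\lceil\sqrt n\,\rceil$. A {\it well} for $A$ is an even form $W\ge0$
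which vanishes exactly on $A$, with nondegenerate minima. The wells for
$A$ form a convex set.

Call $A$ {\it general} if it imposes independent conditions on forms of
degree $m-1$. This is a Zariski open condition, and it holds for subsets
of a square grid with $(m/2)^2$ points. The ideal of a general set is
generated in degrees $\le m$. Hence the sum of squares of a basis of its
part of degree $m$ is a well of degree $2m$. Call $A$ {\it almost
general} if some $n-1$ of its points impose independent conditions in
degree $m-1$. Using an additional quadratic factor for the last point, we
get a well of degree $2m+2\le10\sqrt n$, which depends continuously on
$A$ locally. By convexity, wells can be chosen continuously along any
path of almost general sets. Any path of configurations with almost
general ends can be approximated by such a path with the same ends: move
one point at a time, stopping at general sets.

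A {\it cloud} with $n$ centers is a form $W-S$ of degree $\le2m+2$, where
$W$ is a well for an almost general set of $n$ points, $S$ is an
everywhere positive form, and $W-\eps S$ is regular for all $0<\eps\le1$.
It has $n$ empty ovals, whose discs shrink to the centers as $\eps\to0$.
For a compact family of pairs $(W,S)$, the forms $W-\eps S$ are clouds
for all small $\eps$. A {\it tower} over a regular form $C$ is a product
$CP_k\cdots P_1$, where each $P_h$ is a cloud whose closed discs miss
$V(CP_k\cdots P_{h+1})$. A tower is a regular form.

\begin{lemma}\label{l-tower}
(1) A path $C_t$ of regular forms, suitably reparametrized, lifts to a
path of towers starting at any given tower over $C_0$.

(2) Let $CP_k\cdots P_1$ and $CP_k'\cdots P_1'$ be towers. Suppose that
there are bijections between the ovals of $P_h$ and $P_h'$ which,
together with the identity on the components of $C$, preserve the nesting
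of ovals. Then the two towers are joined by a path of towers over $C$.
\end{lemma}

\begin{proof}
We use induction on $k$.

(1) The ambient isotopy induced by $C_t$ carries the centers of $P_k$
along a path in the complement of $V(C_t)$. Approximate it by a path of
almost general sets, and choose wells $W_t$ starting at the given one.
Keeping $C_0$ fixed, shrink $P_k$ to $W_0-\eps S$ with small $\eps$. Then
follow $C_t(W_t-\eps S)$. This is a path of regular forms, and the
remaining clouds are lifted along it by induction.

(2) Corresponding centers of $P_k$ and $P_k'$ lie in the same component
of $\RP\setminus V(C)$. The space of ordered configurations in a
connected surface is connected. So we can shrink $P_k$, move its centers
to the corresponding centers of $P_k'$, adjust $W$ and $S$ by convexity,
and expand the result to $P_k'$. Lift this path to the remaining clouds
by (1). Then apply the induction hypothesis to the two towers over
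$CP_k'$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

{\bf Step 1}. Changing signs, we may assume that $F$ and $G$ are
normalized. If their zero sets are empty, join them by a segment.
Otherwise let $T$ be a connecting oval for $F$ (Lemma \ref{l-arc}). By
Lemma \ref{l-grow}, $F$ is equivalent in degree $O(d)$ to a smoothing of
the diagram $N=FT$.

Order the components of $V(F)$ so that the heights of the ovals do not
decrease and the one-sided component, if any, comes last. We follow the
components, with their heights, through all isotopies. We claim that each
component but the last can in turn be moved into a tower
$$CP_h\cdots P_1\ ,$$
where $C$ is a smoothing of $N$ carrying the components not yet moved, and
$P_j$ carries the moved ovals of height $j$.

Let the next oval $\omega$ have height $h$. All ovals inside it have
already been moved, so it is an empty oval of $C$. Since $V(N)$ is
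connected, some neck joins $\omega$ to another component of $C$.
Proposition \ref{p-extr} gives a path of degree $O(d)$ from $C$ to $C'O$,
where $C'$ is again a smoothing of $N$. Lift it to towers by Lemma
\ref{l-tower}(1).

If $\omega$ is the first oval of height $h$, put $P_h=O$; a circle is a
cloud with one center. Otherwise the discs of $O$ and of $P_h$ are
disjoint, because their ovals have the same height. Deform $P_h$ to
$W-\eps$, where $W$ is a well of degree $2m$ for a general set, and $O$
to $W'-\eps$, where $W'$ is a quadratic well. Lift this deformation to
the lower clouds. For small $\eps$ the product
$$(W-\eps)(W'-\eps)=WW'-\eps(W+W'-\eps)$$
is a cloud with one more center. This proves the claim.

{\bf Step 2}. When only the last component is left, $C$ is a simple
smoothing of $N$. By Proposition \ref{p-std} it is equivalent in degree
$O(d)$ to a fixed line or a fixed circle $C_0$. By Lemma
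\ref{l-tower}(1) we arrive at a tower over $C_0$.

Do the same for $G$, with the order of components transported by an
isotopy from $V(F)$ to $V(G)$. The two towers over $C_0$ satisfy the
hypothesis of Lemma \ref{l-tower}(2), so they are joined by a path. At
every moment the base of the tower had degree $O(d)$, and the cloud $P_h$
had degree $\le10\sqrt{N_h}$. This proves (1).

{\bf Step 3}. Let $f$ define a compact curve as in (2). We may assume
that $f>0$ outside a large disc, and then $\deg f$ is even. Let $d'$ be
the largest even number $\le d$. Adding $\eps(1+x^2+y^2)^{d'/2}$, with
$\eps$ growing from $0$ to a small value, we deform $f$ into a regular
form of degree $d'$ which is positive on the line at infinity.

The constructions above can be performed so as to preserve this
positivity. The arcs of Lemma \ref{l-arc} lie in $\R^2$, and so do their
thin ovals. The paths of Lemmas \ref{l-model} and \ref{l-moves} create no
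zeros far from the given curve. A disc in $\RP$ whose boundary lies in
$\R^2$ is contained in $\R^2$, so the bridges of Lemma \ref{l-sweep} stay
in $\R^2$. The forms $F+t$ in Proposition \ref{p-std} are positive at
infinity. Finally, the components of the complement of the curve remain
connected when the line at infinity is removed, so small circles and the
centers of the clouds can be moved inside $\R^2$. This proves (2).

By Proposition \ref{p-nest},
$$10\sum_{h=1}^H\sqrt{N_h}\le60\,d\sum_{h=1}^H\frac1h
\le60\,d\,(1+\log H)\ ,$$
which gives the last assertion. \qed

\end{document}
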